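\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,esint,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{asH}{Assumption (H$_0$)}
\newtheorem*{asM}{Assumption (Mix$^+$)}
\newtheorem*{asS}{Assumption (Stab)}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Md}{\mathbb M}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Bb}{\bar{\boldsymbol B}}
\newcommand{\D}{\operatorname{D}}
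\newcommand{\Div}{\operatorname{div}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Ld}{\mathrm L}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathds 1}
\newcommand{\nm}[2]{\big\|#2\big\|_{\Ld^{#1}(\Omega)}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[The Caflisch--Luke law]{The Caflisch--Luke law for random suspensions\\ without uniform separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the velocity fluctuations of a random suspension of rigid spheres settling in a Stokes fluid, in a periodic tank of size $L$. For uniformly separated particles that satisfy a multiscale variance inequality, Duerinckx and Gloria proved that the velocity variance is at most of order $L$ in dimension $3$. Under the same mixing assumption, and with no minimal distance between particles, we show that in dimension $d\ge3$ the velocity field differs by a bounded remainder from the flow that the density fluctuations generate in the effective fluid. This yields the matching lower bound, the exact constant in the Caflisch--Luke divergence, and a Gaussian scaling limit when the density has one. It also yields a condition on the structure factor that is necessary and sufficient for bounded velocity fluctuations. No diluteness is assumed.

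\bigskip\noindent
{\sc MSC-class:} 35R60; 76M50; 76D07; 60G55; 60K35.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General overview}
This article concerns the instantaneous velocities of rigid spheres that settle in a viscous fluid, when their positions are drawn from a given random ensemble. Duerinckx and Gloria~\cite{DG22} obtained upper bounds on the variance of these velocities for the full multibody problem. Their work leaves three questions open. The first is whether the variance actually diverges with the size of the tank, and with what constant. The second is which ensembles escape the divergence. The third is whether the particles have to be kept a fixed distance apart, which excludes the usual hard-sphere models.

We answer the three questions under the mixing assumption of~\cite{DG22}, by identifying the velocity field up to a remainder that is bounded in dimension $d\ge3$. The proof has three main ingredients.
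\begin{enumerate}[\quad$\bullet$]
\item \emph{Sensitivity of a projection.} Hydrodynamic interactions are encoded in an orthogonal projection. We estimate its response to a local change of the configuration by a Hilbert space argument, which involves neither the pressure nor the flow in narrow gaps.
\item \emph{Plane waves.} We prove moment bounds for the projections of all plane waves at once. By stationarity these control the dual problem for every deterministic test function, and they replace annealed regularity theory.
\item \emph{Clusters.} We show that the variance inequality alone forces clusters of nearly touching particles to be small, as soon as contacts are rare.
\end{enumerate}

\subsection{Review of the physics literature}
Caflisch and Luke~\cite{CL} summed the Stokeslets of independent particles and found that the velocity variance grows linearly with the size of the tank in dimension $3$. Hinch~\cite{Hinch} attributed the growth to convection driven by density fluctuations on the scale of the tank. Koch and Shaqfeh~\cite{KS} observed that it disappears if those fluctuations are suitably suppressed, a property now called hyperuniformity. Simulations in periodic boxes display the divergence~\cite{Ladd}. At finite concentration, it is customary to correct the dilute prediction by the structure factor and the effective viscosity, see e.g.~\cite{SLUW}. Our results prove that this prescription is asymptotically exact.

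\subsection{Discussion of the model}
We use the model of~\cite{DG22}. The tank is the torus $Q_L:=\R^d/L\Z^d$, with $d\ge2$. A \emph{configuration} is a finite set $\Pc_L=\{x_n\}_n\subset Q_L$ with mutual distances at least $2$. The particles are the unit balls $I_n:=B(x_n)$. Their union is $\Ic_L$, and the volume fraction $\lambda_L:=L^{-d}|\Ic_L|$ is bounded away from $1$.

A field $v\in H^1(Q_L)^d$ is \emph{admissible} if $\Div v=0$ in $Q_L$ and $\D v=0$ in $\Ic_L$, where $\D v$ is the symmetrized gradient. Given gravity $e\in\R^d$, the velocity field $\phi_L$ is the unique admissible field with zero mean such that
\begin{equation}\label{eq:model}
\int_{Q_L}\nabla v:\nabla\phi_L=\frac1{1-\lambda_L}\int_{Q_L}(\one_{\Ic_L}-\lambda_L)\,e\cdot v\qquad\text{for all admissible $v$.}
\end{equation}
If no two particles touch, this is the weak form of the Stokes equation in $Q_L\setminus\Ic_L$ with backflow $-\frac{\lambda_L}{1-\lambda_L}e$, with force $|B|e$ and no torque on each particle; see~\cite[Section~1.3]{DG22}. The velocity of $I_n$ is $V_n:=\fint_{I_n}\phi_L$.

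For a random configuration, the velocity $V$ of a typical particle has the law given by $\E^\circ[F(V)]:=\E[\sum_nF(V_n)]/\E[\sharp\Pc_L]$. For unit vectors $\xi$ we set
\[\sigma_L(\xi)^2:=\Var^\circ[\xi\cdot V],\qquad\sigma_L^2:=\E^\circ\big[|V-\E^\circ[V]|^2\big].\]

\subsection{Informal statement of the results}
Let $\bar\phi_L$ be the flow generated by the force in~\eqref{eq:model} in a homogeneous fluid with the effective viscosity of the suspension. It is linear in the particle density. Theorem~\ref{th:1} states that
\[\phi_L=\bar\phi_L+O(1)\qquad\text{for $d\ge3$,}\]
in all stochastic moments. Hence $\sigma_L$ is given by the structure factor up to a bounded error, cf.~Theorem~\ref{th:2}. For an isotropic ensemble in dimension $3$, Theorem~\ref{th:3} gives
\begin{equation}\label{eq:CL}
\lim_{L\uparrow\infty}\frac{\sigma_L^2}L=\frac{\lambda S_0|e|^2}{18\pi^3(1-\lambda)^2\bar\eta^2}\sum_{j\in\Z^3\setminus\{0\}}\frac1{|j|^4},
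\end{equation}
where $\lambda$ is the volume fraction, $S_0$ the structure factor at zero wavenumber, and $\bar\eta$ the effective viscosity.

\subsection{Relation to previous works}
Gloria~\cite{G21} treated a dilute scalar model. For the Stokes problem, \cite[Theorem~2]{DG22} gives $\sigma_L^2\lesssim L$ for $d=3$, $\sigma_L^2\lesssim\log L$ for $d=4$, and $\sigma_L\lesssim1$ for $d>4$. It also gives $\sigma_L\lesssim1$ for $d\ge3$ under a stronger, hyperuniform variance inequality. These results need a uniform gap between particles, and those without hyperuniformity rely on the regularity theory of~\cite{DGq}. Their sharpness is stated there as an expectation. The recent work~\cite{DG26} proves Batchelor's formula for the mean settling speed, again with a uniform gap. To our knowledge, no diverging lower bound on $\sigma_L$ has been proved before for the multibody problem.

Without a gap, qualitative homogenization of non-sedimenting suspensions was proved in~\cite{D22,DGp}. We take from~\cite{DGp} the idea of controlling clusters of close particles. Cluster bounds are derived there for functions of independent variables with controlled action radii, whereas Proposition~\ref{prop:clust} uses only a variance inequality.

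Several other ideas are borrowed. The splitting of the sensitivity into a linear and a nonlinear response, and the observation that the first one dominates, are due to~\cite{DG22}. The buckling between local norms and large-scale averages follows~\cite{JO,DG22}. Minimal radii come from~\cite{AS,GNO}, and the use of Sobolev's inequality to absorb an unbounded weight in Caccioppoli's inequality is as in~\cite{BFO}. The averaged solution operator was studied in Fourier space in~\cite{CN,B18}. The proofs below use none of these results. They rely only on classical inequalities and on Bogovskii's solution of the divergence equation in $\Ld^s$, $1<s<\infty$, on an annulus~\cite[Theorem~III.3.1]{Galdi}.

\subsection*{Notation}
\begin{enumerate}[$\bullet$]
\item We write $\lesssim$ for $\le C\times$, where $C$ may depend on $d$, on the data in the assumptions, and on exponents of stochastic integrability, but not on $L$. We write $\simeq$ for two-sided bounds.
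\item $B_r(x)$ is the metric ball of the torus, $B_r:=B_r(0)$, $B(x):=B_1(x)$, and $B:=B_1$. Integrals are over $Q_L$ by default. We set $\|g\|:=\|g\|_{\Ld^2(Q_L)}$, $\|g\|_U:=\|g\|_{\Ld^2(U)}$, and $[g]_2(x):=(\fint_{B(x)}|g|^2)^{1/2}$.
\item Wavenumbers $k$ range over $\frac{2\pi}L\Z^d$. We set $\omega_k(x):=\exp(ik\cdot x)$ and $\hat g(k):=\fint\omega_{-k}g$. The orthogonal projection onto $k^\perp$ is $P_k$.
\item We fix an even $\chi\in C_c^\infty(B)$ with $\chi\ge0$ and $\int\chi=1$, and set $\chi_t:=t^{-d}\chi(\cdot/t)$.
\item We set $\mu_d(r):=1$ for $d\ge3$, $\mu_2(r):=\log(2+r)^{1/2}$, and $\mu:=\mu_d(L)$. Thus $L^{-d}\sum_{0<|k|\le2}|k|^{-2}\lesssim\mu^2$.
\end{enumerate}

\section{Main results}

\subsection{Assumptions}
We set $\rho_L:=L^{-d}\E[\sharp\Pc_L]$ and $\bar\lambda_L:=\E[\lambda_L]=|B|\rho_L$. The probability of a near contact is
\[\kappa_L(\delta):=\Pm\big[\exists\,n\ne m:\ x_n\in B,\ |x_n-x_m|<2(1+\delta)\big].\]

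\begin{asH}
Each $\Pc_L$ is a random configuration with shift-invariant law, $\inf_L\rho_L>0$, and $\lim_{\delta\downarrow0}\limsup_{L\uparrow\infty}\kappa_L(\delta)=0$.
\end{asH}

If $\Pc_L$ converges locally in law, the last condition only says that the particles of the limiting process almost surely do not touch. In~\cite{DG22} it is assumed that $\kappa_L(\delta)=0$ for some $\delta>0$.

For a function $Y$ of the configuration, let $\partial_{\ell,x}Y(\Pc)$ be the supremum of $|Y(\Pc')-Y(\Pc'')|$ over all configurations $\Pc',\Pc''$ that agree with $\Pc$ outside $B_\ell(x)$.

\begin{asM}
There is $\varpi:\N\to\R^+$, decaying faster than any power, such that for all $L$ and all bounded measurable $Y$,
\[\Var[Y(\Pc_L)]\le\sum_{\ell\ge1}\varpi(\ell)\,\E\int\big(\partial_{\ell,x}Y(\Pc_L)\big)^2dx.\]
\end{asM}

This is the multiscale variance inequality of~\cite{DG1,DG2}, written with integer radii. Since $\partial_{\ell,x}Y$ is nondecreasing in $\ell$, it follows from either of the assumptions (Mix$^+$) and (Hyp$^+$) of~\cite{DG22}.

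\subsection{Effective velocity field}
We define the effective viscosity $\Bb_L$ through its inverse: for symmetric trace-free matrices $E$,
\begin{equation}\label{eq:defB}
E:\Bb_L^{-1}E:=\E\Big[\sup_z\fint\big(2E:z-|z|^2\big)\Big].
\end{equation}
The supremum runs over all fields $z=F+\D v$ that vanish in $\Ic_L$, with $F$ constant, symmetric and trace-free, and $v$ periodic and divergence-free. Thus $\Bb_L$ is the harmonic mean of the usual effective viscosity of the periodic cell. Let $\bar\phi_L$ be the mean-zero solution of
\[-\Div(2\Bb_L\D\bar\phi_L)+\nabla\bar P_L=\frac{\one_{\Ic_L}-\lambda_L}{1-\bar\lambda_L}\,e,\qquad\Div\bar\phi_L=0\qquad\text{in $Q_L$.}\]
We write $\bar G_L(k)$ for the symbol of the solution operator of this Stokes system. It is homogeneous of degree $-2$ and equals $P_k/(\bar\eta|k|^2)$ if $\Bb_L=\bar\eta\Id$.

\begin{theor}[Effective velocity field]\label{th:1}
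Let $d\ge2$ and assume \emph{(H$_0$)} and \emph{(Mix$^+$)}. There is $L_0$ such that for $L\ge L_0$ we have $\Id\le\Bb_L\le C\Id$ and, for all $p<\infty$, $x\in Q_L$, and deterministic $h\in\Ld^2(Q_L)^{d\times d}$,
\begin{align}
\nm p{[\nabla\phi_L]_2(x)}&\lesssim\mu|e|,\label{eq:T1a}\\
\nm p{[\phi_L-\bar\phi_L]_2(x)}&\lesssim\mu^2|e|,\label{eq:T1b}\\
\Big\|\int h:\nabla(\phi_L-\bar\phi_L)\Big\|_{\Ld^p(\Omega)}&\lesssim\mu|e|\,\|h\|.\label{eq:T1c}
\end{align}
Here $\mu=1$ if $d\ge3$.
\end{theor}

\subsection{Velocity fluctuations}
For $k\ne0$ the structure factor is
\[S_L(k):=\E\Big[\Big|\sum_n\omega_{-k}(x_n)\Big|^2\Big]\Big/\,\E[\sharp\Pc_L].\]
Our assumptions imply $S_L(k)\lesssim1$, since the sum is centered and has oscillation $\lesssim\ell^d$.

\begin{theor}[Velocity fluctuations]\label{th:2}
Under the assumptions of Theorem~\ref{th:1}, for $L\ge L_0$ and unit vectors $\xi$,
\begin{equation}\label{eq:T2}
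\sigma_L(\xi)=\frac{|B|\sqrt{\rho_L}}{1-\bar\lambda_L}\Big(L^{-d}\sum_{0<|k|\le1}S_L(k)\,|\xi\cdot\bar G_L(k)e|^2\Big)^{\frac12}+O(\mu^2|e|).
\end{equation}
In particular, the following hold.
\begin{enumerate}[(i)]
\item \emph{Divergence:} If $S_L(k)\ge c$ for $0<|k|\le c$, for some $c>0$, then for $L$ large,
\[\sigma_L^2\simeq_c|e|^2\times\begin{cases}L^2,&d=2,\\ L,&d=3,\\ \log L,&d=4.\end{cases}\]
\item \emph{Screening:} If $d\ge3$, then $\sigma_L$ stays bounded as $L\uparrow\infty$ if and only if
\[\limsup_{L\uparrow\infty}\,L^{-d}\sum_{0<|k|\le1}S_L(k)\frac{|P_ke|^2}{|k|^4}<\infty.\]
\end{enumerate}
\end{theor}

For $d=3$, a bound $S_L(k)\lesssim|k|^\alpha$ with $\alpha>1$ therefore suffices for screening, while $S_L(k)\simeq|k|$ gives $\sigma_L^2\simeq|e|^2\log L$. The hyperuniform variance inequality of~\cite{DG22}, which entails $S_L(k)\lesssim|k|^2$, is not needed to bound the variance.

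\subsection{Large-volume limit}
To pass to the limit we need the ensembles to converge.

\begin{asS}
There is a point process $\Pc$ on $\R^d$, with intensity $\rho$ and volume fraction $\lambda:=|B|\rho$, such that the law of $\Pc_L\cap B_R$ converges in total variation to that of $\Pc\cap B_R$ for every $R$. Moreover, for some $S_0\ge0$,
\[\lim_{r\downarrow0}\,\limsup_{L\uparrow\infty}\sup_{0<|k|\le r}|S_L(k)-S_0|=0.\]
\end{asS}

\begin{theor}[Caflisch--Luke law]\label{th:3}
Assume \emph{(H$_0$)}, \emph{(Mix$^+$)} and \emph{(Stab)}. Then $\bar G_L$ converges to a limit $\bar G$ locally uniformly on $\R^d\setminus\{0\}$. If the law of $\Pc$ is $O(d)$-invariant, then $\bar G(k)=P_k/(\bar\eta|k|^2)$ for some $\bar\eta\in[1,\infty)$. Set $c_0:=\rho|B|^2S_0/(1-\lambda)^2$.
\begin{enumerate}[(i)]
\item As $L\uparrow\infty$,
\begin{align*}
L^{d-4}\sigma_L(\xi)^2&\to c_0\sum_{j\in\Z^d\setminus\{0\}}|\xi\cdot\bar G(2\pi j)e|^2&&\text{if $d=2,3$,}\\
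(\log L)^{-1}\sigma_L(\xi)^2&\to\frac{c_0}{(2\pi)^4}\int_{\mathbb S^3}|\xi\cdot\bar G(\theta)e|^2\,d\theta&&\text{if $d=4$.}
\end{align*}
In particular, \eqref{eq:CL} holds in the isotropic case.
\item Let $d=2,3$, and let $W$ be a white noise on $Q_1$. Assume that the variables $(\rho_LL^d)^{-1/2}\sum_n\omega_{-2\pi j/L}(x_n)$, $j\ne0$, converge in finite-dimensional distributions to the Fourier coefficients of $\sqrt{S_0}\,W$. Then $L^{\frac d2-2}\phi_L(L\cdot)$ converges in law in $\Ld^2(Q_1)^d$ to the Gaussian field $\Phi$ with $\hat\Phi(k)=\sqrt{c_0}\,\hat W(k)\bar G(k)e$ and $\hat\Phi(0)=0$. Moreover, $L^{\frac d2-2}V$ converges in law to $\Phi(0)$.
\end{enumerate}
\end{theor}

\subsection{Examples and limitations}
\begin{ex}[Mat\'ern process]
Take a Poisson process of any intensity $z>0$ on $Q_L$ with independent uniform marks. Keep the points whose mark is smaller than that of every other point at distance less than $2$. There is no minimal gap, but $\kappa_L(\delta)\lesssim z^2\delta$. Adding a Poisson point at $x$ only changes $\Pc_L$ in $B_3(x)$, so (Mix$^+$) follows from the Poincar\'e inequality for the Poisson process. The finite range of dependence gives (Stab) and the central limit theorem required in Theorem~\ref{th:3}(ii).

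To see that $S_0>0$, take $\simeq L^d$ unit balls at mutual distance at least $10$ and condition on the Poisson process outside them. The balls then contribute independently to $\sum_n\omega_{-k}(x_n)$. A ball with no other Poisson point within distance $4$ contains one center with probability $1-\exp(-z|B|)$ and none otherwise, so it contributes a variance $\gtrsim_z1$. Thus all three theorems apply, and the limit~\eqref{eq:CL} is positive.
\end{ex}

Assumption (Mix$^+$) also holds for random parking~\cite{DG2}. For the hard-sphere Gibbs measure it follows from a uniform spectral gap for the birth-and-death dynamics; see~\cite{KL,GJ} for such gaps at low activity.

The proofs use the last condition in (H$_0$) only through Proposition~\ref{prop:clust}, so contacts of small positive probability are allowed. We do not treat percolating networks of contacts, for which the effective viscosity can be infinite. In dimension $2$ our remainder is $O(\log L)$, so the bound $\sigma_L\lesssim(\log L)^{1/2}$ of~\cite{DG22} for separated hyperuniform ensembles is not improved.

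\section{Effective velocity field}
From now on $|e|=1$, $L$ is large, and we drop the subscript $L$.

\subsection{Structure of the proof}
Let $\Md$ be the space of complex symmetric trace-free matrices. We work in $\Ld^2(Q_L;\Md)$, with $\langle h,g\rangle:=\int\bar h:g$, and consider the closed subspaces
\[\Dc:=\{\D v:v\in H^1(Q_L)^d,\ \Div v=0\},\qquad\Dc^+:=\Md\oplus\Dc.\]
The symbol $\Dc^\star$ stands for either of them, and $\Dc^\star_\Ic$ consists of the elements of $\Dc^\star$ that vanish in $\Ic$. Let $\Gamma^\star$ and $\Pi^\star$ be the orthogonal projections onto $\Dc^\star$ and $\Dc_\Ic^\star$.

The operator $\Gamma^\star$ is a Fourier multiplier. For $k\ne0$ its symbol projects onto
\[\Dc(k):=\{k\otimes\xi+\xi\otimes k:\ \xi\in\mathbb C^d,\ k\cdot\xi=0\},\]
while $\Gamma(0)=0$ and $\Gamma^+(0)=\Id$. By stationarity, $\E\Pi^\star$ is also a Fourier multiplier, of norm at most $1$. We denote the symbol of $\E\Pi$ by $m(k)$. By~\eqref{eq:defB}, $\Bb^{-1}E=\E\fint\Pi^+E$. Let $\bar\Pi$ be the multiplier whose symbol $\bar m(k)$ is the inverse of $\Gamma(k)\Bb\Gamma(k)$ on $\Dc(k)$, extended by zero.

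Let $\Vc h$ be the mean-zero divergence-free field with $\D\Vc h=\Gamma h$, so that $|\widehat{\Vc h}(k)|\le\sqrt2|k|^{-1}|\hat h(k)|$. Set $f:=\one_\Ic-\lambda_L$ and define $g^\circ\in\Dc$, the strain of the flow without interactions, by
\begin{equation}\label{eq:gcirc}
\langle h,g^\circ\rangle=\tfrac12\int f\,e\cdot\overline{\Vc h}=\tfrac12\int_\Ic e\cdot\overline{\Vc h}.
\end{equation}
The fields $u:=(1-\lambda_L)\phi$ and $\bar u:=(1-\bar\lambda_L)\bar\phi$ satisfy $\D u=\Pi g^\circ$ and $\D\bar u=\bar\Pi g^\circ$. Hence
\begin{equation}\label{eq:split}
\D(u-\bar u)=(\Pi-\E\Pi)g^\circ+(\E\Pi-\bar\Pi)g^\circ.
\end{equation}
The first proposition is the basic estimate, and the next two bound the two terms. In all of them $p<\infty$ and $h$ is deterministic.

\begin{prop}[Plane waves]\label{prop:wave}
For all $k$ and all $F\in\Md$ with $|F|=1$,
\[\nm p{[\Pi^\star\omega_kF]_2(0)}\lesssim1,\qquad\nm p{\langle h,(\Pi^\star-\E\Pi^\star)\omega_kF\rangle}\lesssim\|h\|.\]
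\end{prop}

\begin{prop}[Random error]\label{prop:rand}
We have
\[\nm p{[\D u]_2(0)}\lesssim\mu,\qquad\nm p{\langle h,(\Pi-\E\Pi)g^\circ\rangle}\lesssim\mu\|h\|.\]
\end{prop}

\begin{prop}[Systematic error]\label{prop:syst}
We have $\Id\le\Bb\le C\Id$ and, for $k\ne0$,
\[|m(k)-\bar m(k)|\lesssim|k|\,\mu_d(1/|k|).\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{th:1}]
We use the bounds on linear statistics of Lemma~\ref{lem:lin} below. Proposition~\ref{prop:syst} gives $\|\Vc(\E\Pi-\bar\Pi)h\|\lesssim\mu\|h\|$. By~\eqref{eq:gcirc}, \eqref{eq:split} and Proposition~\ref{prop:rand}, we get $\nm p{\langle h,\D(u-\bar u)\rangle}\lesssim\mu\|h\|$. Next,
\[\phi-\bar\phi=\frac{u-\bar u}{1-\lambda_L}+\frac{\lambda_L-\bar\lambda_L}{1-\lambda_L}\,\bar\phi,\]
where $\nm{2p}{\lambda_L-\bar\lambda_L}\lesssim L^{-d/2}\le L^{-1}$ and $\nm{2p}{\langle h,\D\bar\phi\rangle}\lesssim L\|h\|$. For divergence-free $v$, the gradient $\nabla v$ is obtained from $\D v$ by a bounded multiplier. This proves~\eqref{eq:T1c}.

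Korn's inequality gives $[\nabla\phi]_2\lesssim[\D\phi]_2+|\chi*\nabla\phi|$. So~\eqref{eq:T1a} follows from Proposition~\ref{prop:rand}, from~\eqref{eq:T1c}, and from $\nm p{\nabla\bar\phi(x)}\lesssim\mu$. Finally, $v:=\phi-\bar\phi$ has zero mean, so each component of $\chi*v(x)$ equals $\int h:\nabla v$ for some $h$ with $\|h\|\lesssim\mu$. Since $[v]_2\lesssim|\chi*v|+[\nabla v]_2$, we obtain~\eqref{eq:T1b}.
\end{proof}

\subsection{Preliminaries}

\subsubsection{Higher moments}
The following is a variant of~\cite[Proposition~1.10]{DG1}.

\begin{lem}\label{lem:mom}
Let $Y$ be bounded, $p\ge1$, and $n\ge0$. If $\nm p{\int(\partial_{\ell,x}Y)^2dx}\le\ell^nA^2$ for all $\ell\ge1$, then $\nm{2p}{Y-\E Y}\lesssim_{p,n}A$.
\end{lem}

\begin{proof}
We may assume that $Y$ is real and centered, so that $\nm2Y\lesssim A$. We have $\partial_{\ell,x}|Y|^p\le p(|Y|+\partial_{\ell,x}Y)^{p-1}\partial_{\ell,x}Y$. By monotonicity in the ball, $\sup_x(\partial_{\ell,x}Y)^2\lesssim\int(\partial_{\ell+1,x}Y)^2dx$. Applying (Mix$^+$) to $|Y|^p$ thus gives
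\[\nm{2p}Y^{2p}\lesssim\nm pY^{2p}+A^2\nm{2p}Y^{2p-2}+A^{2p}.\]
We conclude by Young's inequality and $\nm pY\le\e\nm{2p}Y+C_\e\nm2Y$.
\end{proof}

\begin{lem}[Linear statistics]\label{lem:lin}
For deterministic $\zeta$ we have $\nm p{\int\zeta f}\lesssim\|\zeta\|$, and $\nm p{\lambda_L-\bar\lambda_L}\lesssim L^{-d/2}$. If $T$ is a multiplier whose symbol is smooth away from $0$ and homogeneous of degree $-1$, then $\nm p{Tf(x)}\lesssim_T\mu$.
\end{lem}

\begin{proof}
We have $\partial_{\ell,x}\int_\Ic\zeta\lesssim\ell^{d/2}\|\zeta\|_{B_{\ell+1}(x)}$. Apply Lemma~\ref{lem:mom} with $\zeta-\fint\zeta$ and with the constant $L^{-d}$ to get the first two claims. For the last one, split the symbol smoothly at $|k|\simeq1$. The low-frequency kernel has $\Ld^2$ norm $\lesssim\mu$. The high-frequency kernel is bounded in $\Ld^1$, and $|f|\le1$.
\end{proof}

The last claim applies to $g^\circ$ and $\nabla\triangle^{-1}f$, and to $\nabla\bar\phi$ once $\Bb\le C\Id$ is known.

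\subsubsection{Clusters}
Given $\delta\in(0,1]$, link two particles if $|x_n-x_m|<2(1+\delta)$. A \emph{cluster} is the union of the particles of a connected component. Let $N_n$ be the number of particles in the cluster of $I_n$. The next result is proved in Appendix~\ref{app}.

\begin{prop}\label{prop:clust}
Assume stationarity and \emph{(Mix$^+$)}. There is $\e_*>0$, depending only on $d$ and $\varpi$, such that $\kappa_L(\delta)\le\e_*$ implies $\E[\sum_{n:x_n\in B}N_n^p]\lesssim_p1$ for all $p<\infty$.
\end{prop}

By (H$_0$) we can fix $\delta$ such that this applies for all large $L$. For a cluster $J$, choose one of its centers $x_J=x_n$, and set $r_J:=4N_n$ and $B_J:=B_{2r_J}(x_J)$. The sets $J+B_\delta$ are pairwise disjoint, and $J+B_\delta\subset B_{r_J}(x_J)$ for any choice of $x_J$. Define the stationary field
\[r_\circ(x):=1\vee\max_n\Big(8N_n-\tfrac1{8d}|x-x_n|\Big).\]
It is $\frac1{8d}$-Lipschitz, and all its moments are bounded by Proposition~\ref{prop:clust}. On $B_J$ we have $r_\circ\ge r_J$, hence $\sup_{B_J}r_\circ\le2\inf_{B_J}r_\circ$. A point $x$ belongs to at most $Cr_\circ(x)^d$ of the balls $B_J$.

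Given $\ell$ and $x$, let $K_{\ell,x}$ be the union of $B_{\ell+1}(x)$ and of the clusters at distance less than $2\delta$ from that ball. Such a cluster has a center in $B_{\ell+4}(x)$, so
\begin{equation}\label{eq:K}
K_{\ell,x}+B_\delta\subset B_t(x),\qquad t:=\tfrac12r_\circ(x)+6\ell.
\end{equation}
Suppose that $\Pc'$ agrees with $\Pc$ outside $B_\ell(x)$. Then each particle of $\Pc$ or $\Pc'$ either lies in $K_{\ell,x}$, or belongs to a cluster common to $\Pc$ and $\Pc'$ at distance at least $2\delta$ from $K_{\ell,x}$.

Set $a:=d+6$. We call a radius $R\ge16$ \emph{regular} if
\[\sup_{B_{4R}}r_\circ^a\le R\qquad\text{and}\qquad\int_{B_{4R}}r_\circ^{ad}\le C_0R^d.\]

\begin{lem}\label{lem:reg}
For a suitable $C_0\lesssim1$, each $R\ge16$ is regular with probability at least $1-C_pR^{-p}$, for all $p$.
\end{lem}

\begin{proof}
For the supremum, use the moments of $r_\circ$ and a union bound. Let $Y:=\int_{B_{4R}}r_\circ^{ad}$, so that $\E Y\lesssim R^d$. Under a change in $B_\ell(x)$, the clusters that are not common to the two configurations have $\lesssim t^d$ particles, with $t$ as in~\eqref{eq:K}. So $r_\circ$ changes only in $B_{Ct^d}(x)$, and where it changes both values are $\lesssim t^d$. Hence $\partial_{\ell,x}Y\lesssim t^C\one_{|x|\le4R+Ct^d}$. Minkowski's inequality gives $\nm p{\int(\partial_{\ell,x}Y)^2dx}\lesssim\ell^{C_p}R^d$, and Lemma~\ref{lem:mom} yields $\nm p{Y-\E Y}\lesssim R^{d/2}$.
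\end{proof}

\subsubsection{Construction of test fields}
The remaining preliminaries are deterministic, except for Lemma~\ref{lem:buck}.

\begin{lem}[Cut-off]\label{lem:cut}
Let $K+B_\delta\subset B_t(x)$ with $1\le t<L/4$. There is a linear map $T_K:\Dc^+\to\Dc$ such that $T_Kz=z$ in $K$ and $\|T_Kz\|\lesssim t^2\|z\|_{B_{2t}(x)}$. Moreover, $T_Kz$ is the symmetrized gradient of a divergence-free field supported in $K+B_\delta$.
\end{lem}

\begin{proof}
In $B_{2t}(x)$ write $z=\D v$ with $\Div v=0$. After subtracting a rigid motion, Korn's inequality gives $\|\nabla v\|_{B_{2t}(x)}+t^{-1}\|v\|_{B_{2t}(x)}\lesssim\|z\|_{B_{2t}(x)}$. A cut-off and Bogovskii's operator give a divergence-free $\tilde v\in H^1_0(B_{2t}(x))^d$ with $\tilde v=v$ in $B_t(x)$ and $\|\nabla\tilde v\|\lesssim\|z\|_{B_{2t}(x)}$.

The skew-symmetric field $A_{ij}:=\triangle^{-1}(\partial_j\tilde v_i-\partial_i\tilde v_j)$ on $\R^d$ satisfies $\Div A=\tilde v$ and $\|\nabla^2A\|_{\R^d}\lesssim\|\nabla\tilde v\|$. Subtract a skew-symmetric affine field so that $\|A\|_{H^2(B_t(x))}\lesssim t^2\|z\|_{B_{2t}(x)}$. This changes $\Div A$ by a constant. Take $\zeta$ supported in $K+B_\delta$, equal to $1$ near $K$, with $\|\zeta\|_{C^2}\lesssim1$, and set $T_Kz:=\D\Div(\zeta A)$. The field $\Div(\zeta A)$ is divergence-free since $A$ is skew-symmetric.
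\end{proof}

\begin{lem}[Restoring rigidity]\label{lem:rig}
Let $y\in\Dc^\star$, $z\in\Dc^+_\Ic$, and let $\eta$ be a Lipschitz function. Let $\mathcal J$ be a family of clusters with $r_J<L/4$, such that $y$ vanishes in all other clusters. Set $U:=\bigcup_{J\in\mathcal J}B_J$ and $\varphi:=|y-\eta z|+\|\nabla\eta\|_{\Ld^\infty}|z|$. There is $\tilde y\in\Dc^\star_\Ic$ such that $\tilde y-y$ is the symmetrized gradient of a divergence-free field supported in $U$, and
\[\int r_\circ^{-s}|\tilde y-y|^2\lesssim\int_Ur_\circ^{a-s}\varphi^2\qquad\text{for $s\in\{0,a\}$.}\]
\end{lem}

\begin{proof}
Set $\tilde y:=y-\sum_{J\in\mathcal J}T_J(y-\eta(x_J)z)$. The terms of the sum have disjoint supports, and $\tilde y=\eta(x_J)z=0$ in $J$. In $B_J$ we have $|y-\eta(x_J)z|\lesssim r_J\varphi$, so $J$ contributes at most $C\int_{B_J}r_\circ^{6-s}\varphi^2$. The overlap of the balls $B_J$ costs a factor $r_\circ^d$.
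\end{proof}

\subsubsection{Sensitivity of the projection}
We set $b_\ell(x):=d(r_\circ(x)+12\ell)$, which is $\frac18$-Lipschitz, and
\begin{align*}
N_{\ell,x}(g)&:=\|g\|_{B_{b_\ell(x)}(x)}+\|\Pi^\star g\|_{B_{b_\ell(x)}(x)},\\
\Ec_\ell[g](x)&:=b_\ell(x)^{d+8}\int_{B_{4b_\ell(x)}(x)}\big(|g|^2+|\Pi^\star g|^2\big).
\end{align*}

\begin{lem}\label{lem:sens}
Let $\Pc'$ agree with $\Pc$ outside $B_\ell(x)$, and let $\Pi^{\star\prime}$ be the corresponding projection. Then
\begin{equation}\label{eq:sens}
|\langle h,(\Pi^{\star\prime}-\Pi^\star)g\rangle|\lesssim b_\ell(x)^4N_{\ell,x}(h)N_{\ell,x}(g).
\end{equation}
In addition,
\begin{equation}\label{eq:sens2}
\int b_\ell(x)^8N_{\ell,x}(h)^2N_{\ell,x}(g)^2\,dx\lesssim\int\big([h]_2^2+[\Pi^\star h]_2^2\big)\,\Ec_\ell[g].
\end{equation}
\end{lem}

\begin{proof}
We omit $\star,\ell,x$. If $t\ge L/4$ in~\eqref{eq:K}, then $B_b(x)=Q_L$ and~\eqref{eq:sens} is trivial. Otherwise let $T:=T_{K_{\ell,x}}$. Then $Tz$ is supported in $B_b(x)$ and $\|Tz\|\lesssim b^2\|z\|_{B_b(x)}$. If $z$ belongs to $\Dc_\Ic$ or to $\Dc_{\Ic'}$, then $z-Tz$ belongs to both.

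Let $w:=\Pi g$, $w':=\Pi'g$, and $z:=w'-w+Tw\in\Dc_{\Ic'}$. Since $g-w'\perp\Dc_{\Ic'}$ and $g-w\perp\Dc_\Ic$,
\[\|z\|^2=\langle z,g-w\rangle+\langle z,Tw\rangle=\langle Tz,g-w\rangle+\langle z,Tw\rangle\lesssim b^2N(g)\|z\|.\]
Hence $\|w'-w\|\lesssim b^2N(g)$. The same orthogonality relations give
\[\langle h,w'-w\rangle=\langle h-\Pi h,w'\rangle+\langle\Pi h,w'-g\rangle=\langle h-\Pi h,Tw'\rangle+\langle T\Pi h,w'-g\rangle,\]
and~\eqref{eq:sens} follows. If $|x-y|\le b(x)$ and $|y-y'|\le1$, then $b(x)\simeq b(y')$ and $B_{b(x)}(x)\subset B_{4b(y')}(y')$. So~\eqref{eq:sens2} follows from Fubini's theorem.
\end{proof}

\subsubsection{From averages to local norms}

\begin{lem}[Caccioppoli's inequality]\label{lem:cac}
Let $R\le L/10$ be regular, let $w\in\Dc^+_\Ic$, and set $O:=B_{4R}\setminus B_R$. There is a divergence-free field supported in $B_{4R}$ whose symmetrized gradient $\tilde y$ satisfies
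\begin{equation}\label{eq:cac0}
\tilde y\in\Dc_\Ic,\qquad\tilde y=w\ \text{in $B_R$},\qquad\|\tilde y\|_O\lesssim\|w\|_O.
\end{equation}
If $w=\Pi^\star g$, then for all $\theta\in[\frac1R,1]$,
\begin{align}
\|w\|_{B_R}^2&\lesssim\|g\|^2_{B_{4R}}+\|w\|_O^2,\label{eq:cac1}\\
\|w\|_{B_R}^2&\lesssim\|g\|^2_{B_{4R}}+\theta^{\frac12}\|w\|_{B_{4R}}^2+\theta^{-\frac32}\|\chi_{\theta R}*w\|_{B_{3R}}^2.\label{eq:cac2}
\end{align}
\end{lem}

\begin{proof}
Let $O':=B_{3R}\setminus B_{2R}$. In $B_{4R}$ write $w=\D v$, with $\Div v=0$ and $v$ orthogonal to rigid motions in $\Ld^2(O')$. For $s:=\frac{2d}{d-1}$, the Korn and Gagliardo--Nirenberg inequalities give
\[\|v\|_{O'}\lesssim R\|w\|_{O'},\qquad\|v\|_{\Ld^s(O')}^2\lesssim\|v\|_{O'}\|w\|_{O'}.\]
Take $\eta\in C_c^\infty(B_{3R};[0,1])$ with $\eta=1$ in $B_{2R}$ and $|\nabla\eta|\lesssim R^{-1}$. Let $\beta$ be Bogovskii's solution of $\Div\beta=\nabla\eta\cdot v$ in $O'$, and set $y:=\D(\eta v-\beta)\in\Dc$. Then $y-\eta w$ is supported in $O'$, with $\Ld^s$ norm $\lesssim R^{-1}\|v\|_{\Ld^s(O')}$.

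We apply Lemma~\ref{lem:rig} with $z=w$, to the clusters for which $B_J$ meets $O'$. They have $r_J\le R/4$, so $U\subset O$. We obtain $\tilde y=\eta w+\kappa$ with $\kappa$ supported in $O$. By H\"older's inequality and the regularity of $R$,
\begin{equation}\label{eq:kappa}
\|\kappa\|^2\lesssim\|r_\circ^a\|_{\Ld^d(O)}\|y-\eta w\|^2_{\Ld^s(O')}+R^{-1}\|w\|_O^2\lesssim R^{-1}\big(\|v\|_{O'}+\|w\|_O\big)\|w\|_O.
\end{equation}
In particular $\|\kappa\|\lesssim\|w\|_O$, which proves~\eqref{eq:cac0}. If $w=\Pi^\star g$, then $\langle\tilde y,w-g\rangle=0$, and Young's inequality gives
\[\|w\|^2_{B_R}\lesssim\|g\|_{B_{4R}}^2+\|\kappa\|\,\|w\|_O.\]
This proves~\eqref{eq:cac1}. Convolution with $\chi_{\theta R}$ preserves rigid motions. Applying Korn's inequality to $v$ and to $\chi_{\theta R}*v$, we find
\[R^{-1}\|v\|_{O'}\le R^{-1}\inf_{r\text{ rigid}}\|v-r\|_{B_{3R}}\lesssim\theta\|w\|_{B_{4R}}+\|\chi_{\theta R}*w\|_{B_{3R}}.\]
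Inserting this into~\eqref{eq:kappa} and using Young's inequality gives~\eqref{eq:cac2}.
\end{proof}

\begin{lem}[Buckling]\label{lem:buck}
There is $p_0\lesssim1$ such that for each $p\ge p_0$ the following holds with some $\gamma\in(0,\frac p{p+1})$. Let $g$ be a random field, $w:=\Pi^\star g$, and $A\ge1$. Assume that $\chi_t*w=Y_t+Y_t'$ for $1\le t\le L/10$, and that for all $x$ and all $q<\infty$,
\[\nm q{[g]_2(x)}+\nm q{Y_t(x)}\le C_q,\qquad\nm{2p}{Y_t'(x)}^2\le t^{-d}A.\]
Then $\nm{p+1}{\Ec_\ell[g](0)}\lesssim\ell^{2d+9}A^\gamma$ for all $\ell\ge1$, with a constant that depends on $p$ and $(C_q)_q$.
\end{lem}

\begin{proof}
The radii $R,R',R_0,R_1$ below are powers of $4$. Set $\Psi(R):=\|w\|^2_{B_R}$. Let $R_0$ be the least radius, above a large constant to be chosen, such that every $R\ge R_0$ is regular and satisfies $\|g\|_{B_{10dR}}^2\le R^{d+1/2}$. By Lemma~\ref{lem:reg} and the assumption on $g$, all moments of $R_0$ are bounded. For $R\ge R_0\vee\frac L{10}$ we have $\Psi(R)\le\|g\|^2\le R^{d+1/2}$. We can thus define $R_1$ as the least $R\ge R_0$ such that $\Psi(R')\le R'^{\,d+1}$ for all $R'\ge R$.

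\step1 Hole filling.
By~\eqref{eq:cac1} there is $\e\in(0,\frac12]$, independent of $p$ and $g$, such that $\Psi(R)\le4^{-\e}\Psi(4R)+R^{d+1/2}$ for all $R\ge R_0$. Iterating up to $R_1$ gives $\Psi(R)\lesssim RR_1^{d+1-\e}$ for $R_0\le R\le R_1$. Hence $\Psi(R)\lesssim R^{d+1}R_1^{d+1-\e}$ for all $R\ge R_0$. As $b_\ell(0)\lesssim\ell R_0$, we obtain
\begin{equation}\label{eq:hole}
\Ec_\ell[g](0)\lesssim(\ell R_0)^{2d+9}R_1^{d+1-\e}.
\end{equation}

\step2 Moments of $R_1$.
Suppose that $R_1=4R$ and $R_0\le R$. Then $\Psi(R)>R^{d+1}$, so $R<L/10$, while $\Psi(4R)\le(4R)^{d+1}$. We apply~\eqref{eq:cac2} with a small constant $\theta$, and then choose the lower bound on $R_0$ large. This yields $\fint_{B_{3R}}|\chi_{\theta R}*w|^2\gtrsim R$. By Markov's and Jensen's inequalities, for all $q$,
\[\Pm[R_1=4R]\lesssim\Pm[R_0>R]+R^{-q}+R^{-p}(R^{-d}A)^p.\]
Therefore $\E[R_1^{(d+1)p-1}]\lesssim A^p$. For $p\ge p_0:=(d+2)/\e$ we have $(d+1-\e)(p+1)<(d+1)p-1$. H\"older's inequality in~\eqref{eq:hole} then gives the claim with
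\[\gamma:=\frac{(d+1-\e)\,p}{(d+1)p-1}<\frac p{p+1}.\qedhere\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:wave}}
It suffices to treat $p\ge p_0$. The fields $\Ec_\ell[\omega_kF]$ are stationary, since a shift only multiplies $\omega_k$ by a phase. Define
\[\Ac:=\sup_{\ell\ge1}\ \sup_k\ \sup_{|F|=1}\ \ell^{-(2d+9)}\nm{p+1}{\Ec_\ell[\omega_kF](0)}.\]
This is finite for each $L$, because $r_\circ\lesssim L^d$ and $\|\Pi^\star\omega_kF\|^2\le L^d$. Also $\Ac\gtrsim1$.

\step1 Proof that for deterministic $h$ and bounded stationary $Z\ge0$,
\begin{equation}\label{eq:transfer}
\Big\|\int Z\big([h]_2^2+[\Pi^\star h]_2^2\big)\Big\|_{\Ld^p(\Omega)}\lesssim\Ac^{\frac1p}\|h\|^2\nm{p+1}{Z(0)}.
\end{equation}
The weight $\nu:=[h]_2^2+[\Pi^\star h]_2^2$ satisfies $\int\nu\le2\|h\|^2$. By Jensen's inequality,
\[\E\Big[\Big(\int Z\nu\Big)^p\Big]\le(2\|h\|^2)^{p-1}\,\E\int Z^p\nu.\]
The last expectation is a bounded Hermitian form in $h$ that is invariant under translations. It is therefore diagonal in Fourier space:
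\[\E\int Z^p\nu=L^d\sum_k\E\Big[Z(0)^p\big(|\hat h(k)|^2+[\Pi^\star\omega_k\hat h(k)]_2^2(0)\big)\Big].\]
For $|F|=1$ we have $1+[\Pi^\star\omega_kF]_2^2\lesssim\Ec_1[\omega_kF]$. So~\eqref{eq:transfer} follows from H\"older's inequality and Parseval's identity.

\step2 Conclusion.
Let $Y:=\langle h,\Pi^\star\omega_kF\rangle$. Lemma~\ref{lem:sens} and~\eqref{eq:transfer} with $Z=\Ec_\ell[\omega_kF]$ give
\[\Big\|\int(\partial_{\ell,x}Y)^2dx\Big\|_{\Ld^p(\Omega)}\lesssim\ell^{2d+9}\Ac^{1+\frac1p}\|h\|^2.\]
By Lemma~\ref{lem:mom},
\begin{equation}\label{eq:wave}
\nm{2p}{\langle h,(\Pi^\star-\E\Pi^\star)\omega_kF\rangle}^2\lesssim\Ac^{1+\frac1p}\|h\|^2.
\end{equation}
We apply Lemma~\ref{lem:buck} to $g=\omega_kF$, with $Y_t:=\chi_t*(\E\Pi^\star)g$, which satisfies $|Y_t|\le1$. Since $\|\chi_t\|^2\lesssim t^{-d}$, estimate~\eqref{eq:wave} allows $A=C\Ac^{1+1/p}$. Taking the supremum over $\ell,k,F$, we get $\Ac\lesssim\Ac^{\gamma(1+1/p)}$. The exponent is less than $1$, so $\Ac\lesssim1$. Both claims follow.\qed

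\subsection{Proof of Proposition~\ref{prop:rand}}
Let $p\ge p_0$ and set
\[\Ac':=\mu^{-2}\sup_{\ell\ge1}\ell^{-(2d+9)}\nm{p+1}{\Ec_\ell[g^\circ](0)}<\infty.\]

\step1 Proof that $v_h:=\Vc(\Pi-\E\Pi)h$ satisfies
\begin{equation}\label{eq:vh}
\nm p{\,\|v_h\|^2}\lesssim\mu^2\|h\|^2.
\end{equation}
Frequencies $|k|>1$ contribute at most $C\|h\|^2$. With $F$ running over an orthonormal basis of $\Md$, self-adjointness gives
\[\|v_h\|^2\lesssim\|h\|^2+L^{-d}\sum_{0<|k|\le1}|k|^{-2}\sum_F|\langle h,(\Pi-\E\Pi)\omega_kF\rangle|^2,\]
and we apply Proposition~\ref{prop:wave}.

\step2 Sensitivity of $Y:=\langle h,(\Pi-\E\Pi)g^\circ\rangle$.
The field $(\Pi-\E\Pi)g^\circ$ is stationary and has zero spatial mean, so $\E Y=0$. Let primes refer to a configuration that agrees with $\Pc$ outside $B_\ell(x)$. By~\eqref{eq:gcirc},
\[Y'-Y=\langle h,(\Pi'-\Pi)g^{\circ\prime}\rangle+\tfrac12\int(\one_{\Ic'}-\one_\Ic)\,e\cdot\overline{v_h}.\]
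The function $\one_{\Ic'}-\one_\Ic$ is bounded by $1$ and supported in $B_{\ell+1}(x)$. So the last term is $\lesssim\ell^{d/2}\|v_h\|_{B_{\ell+1}(x)}$. Splitting frequencies at $|k|=1$ also shows that $\|g^{\circ\prime}-g^\circ\|\lesssim\mu\ell^d$, hence $N_{\ell,x}(g^{\circ\prime})\lesssim N_{\ell,x}(g^\circ)+\mu\ell^d$. Lemma~\ref{lem:sens} now gives
\[\int(\partial_{\ell,x}Y)^2dx\lesssim\int\big([h]_2^2+[\Pi h]_2^2\big)\big(\Ec_\ell[g^\circ]+\mu^2\ell^{2d}b_\ell^{d+8}\big)+\ell^{2d}\|v_h\|^2.\]
By~\eqref{eq:transfer} with $\Ac\lesssim1$, by~\eqref{eq:vh}, and by Lemma~\ref{lem:mom},
\begin{equation}\label{eq:Y}
\nm{2p}Y^2\lesssim\mu^2(1+\Ac')\|h\|^2.
\end{equation}

\step3 Conclusion.
We apply Lemma~\ref{lem:buck} to $g=g^\circ/\mu$, with $Y_t:=\chi_t*(\E\Pi)g$. Lemma~\ref{lem:lin} bounds all moments of $g$. It also bounds those of $Y_t$, by~\eqref{eq:gcirc} and because $\|\Vc(\E\Pi)\chi_tF\|\lesssim\mu|F|$ for $t\ge1$. By~\eqref{eq:Y} we may take $A=C(1+\Ac')$. Thus $\Ac'\lesssim(1+\Ac')^\gamma$, so $\Ac'\lesssim1$. Both claims follow.\qed

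\subsection{Proof of Proposition~\ref{prop:syst}}
The event $\mathcal G:=\{\sup r_\circ<L/4\}$ satisfies $\Pm[\mathcal G^c]\lesssim L^{-1}$. On $\mathcal G$, Lemma~\ref{lem:rig} applies to the family of all clusters.

\step1 Bounds on $\Bb$.
Definition~\eqref{eq:defB} gives $\Bb^{-1}\le\Id$. On $\mathcal G$, Lemma~\ref{lem:rig} with $y=E$ and $z=0$ gives $\tilde y\in\Dc_\Ic^+$ with $\fint\tilde y=E$ and $\fint|\tilde y|^2\lesssim|E|^2\fint r_\circ^a$. Use $s\tilde y$ in~\eqref{eq:defB} on $\mathcal G$, and $0$ elsewhere. We get $E:\Bb^{-1}E\ge(2s\Pm[\mathcal G]-Cs^2)|E|^2$. For $s$ small and $L$ large this yields $\Bb\le C\Id$.

\step2 Modulated test fields.
The estimate on $m(k)$ is trivial for $|k|>1$, so let $0<|k|\le1$. Let $q\perp\Dc_\Ic^\star$, $z\in\Dc_\Ic^+$, and $\eta=\omega_{\pm k}$. On $\mathcal G$ we apply Lemma~\ref{lem:rig} with $y=\Gamma^\star(\eta z)$ and $s=a$. Since $\langle q,\tilde y\rangle=0$,
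\begin{equation}\label{eq:modul}
|\langle q,\eta z\rangle|\lesssim\|r_\circ^{a/2}q\|\,\big(\|(\Id-\Gamma^\star)\eta z\|+|k|\,\|z\|\big).
\end{equation}
Fix unit matrices $F,F'\in\Dc(k)$, and set $E:=\Bb F'$, $w:=\Pi\omega_kF$, and $w^+:=\Pi^+E$. We use~\eqref{eq:modul} in two cases:
\[(\Gamma^\star,q,z,\eta)=(\Gamma^+,\,w^+-E,\,w,\,\omega_{-k})\qquad\text{and}\qquad(\Gamma,\,w-\omega_kF,\,w^+,\,\omega_k).\]
In both, $\E\fint r_\circ^a|q|^2\lesssim1$ by Proposition~\ref{prop:wave}, and $\fint(|q|^2+|z|^2)\lesssim1$ surely.

We claim that in both cases
\begin{equation}\label{eq:comm}
\E\fint|(\Id-\Gamma^\star)\eta z|^2\lesssim\e_k^2,\qquad\e_k:=|k|\,\mu_d(1/|k|).
\end{equation}
The only nonzero mode of $\E z$ is annihilated by $(\Id-\Gamma^\star)\eta$. Indeed, in the first case $\eta\E z$ is constant, and in the second case $\eta\E z=\omega_kF'\in\Dc$. So we may replace $z$ by $z-\E z\in\Dc^+$. By Proposition~\ref{prop:wave}, each Fourier coefficient of this field has second moment $\lesssim L^{-d}$. The symbol of $\Gamma$ is smooth and $0$-homogeneous, so for $k'\ne0$ and $X\in\Dc(k')$,
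\[|(\Id-\Gamma^\star(k'\pm k))X|\lesssim\big(1\wedge\tfrac{|k|}{|k'|}\big)|X|.\]
For $|k'|>1$ we use $\fint|z|^2\lesssim1$. As $|k|\ge2\pi/L$, the left-hand side of~\eqref{eq:comm} is at most
\[C|k|^2+CL^{-d}\sum_{|k'|\le1}\Big(1\wedge\frac{|k|^2}{|k'|^2}\Big)\lesssim\e_k^2.\]

\step3 Conclusion.
By~\eqref{eq:modul}, \eqref{eq:comm}, and $\Pm[\mathcal G^c]\lesssim|k|$,
\[L^{-d}\E\langle w^+-E,\omega_{-k}w\rangle=O(\e_k),\qquad L^{-d}\E\langle\omega_kw^+,w-\omega_kF\rangle=O(\e_k).\]
Both expressions contain the term $L^{-d}\E\langle\omega_kw^+,w\rangle$. Subtracting them, and using $\E w=\omega_km(k)F$ and $\E w^+=F'$, we find
\[\overline{\Bb F'}:m(k)F=\overline{F'}:F+O(\e_k).\]
Since $m(k)=\Gamma(k)m(k)\Gamma(k)$, this means that $\Gamma(k)\Bb\Gamma(k)m(k)=\Gamma(k)+O(\e_k)$. We conclude by multiplying by $\bar m(k)$, which has norm at most $1$.\qed

\section{Velocity fluctuations}

\begin{proof}[Proof of Theorem~\ref{th:2}]
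Let $\psi:=\xi\cdot\bar\phi$ and $s^2:=\E\fint\psi^2$. We split the proof into two steps.

\step1 Proof that $\sigma_L(\xi)=s+O(\mu^2)$.
For any function $F$ we have $\E^\circ[F(V)]=\bar\lambda_L^{-1}\E\fint\sum_n\one_{I_n}F(V_n)$. As $\phi$ has zero mean, \eqref{eq:T1a} and Lemma~\ref{lem:lin} give
\[\E^\circ[V]=\bar\lambda_L^{-1}\E\fint f\phi=-\bar\lambda_L^{-1}\E\fint(\nabla\triangle^{-1}f\cdot\nabla)\phi=O(\mu^2).\]
Poincar\'e's inequality in each particle, \eqref{eq:T1a}, and~\eqref{eq:T1b} then yield
\[\sigma_L(\xi)=\tilde s+O(\mu^2),\qquad\tilde s^2:=\bar\lambda_L^{-1}\E\fint\one_\Ic\psi^2.\]
Writing $\one_\Ic-\bar\lambda_L=f+(\lambda_L-\bar\lambda_L)$ and integrating by parts, we get
\[\bar\lambda_L(\tilde s^2-s^2)=-2\,\E\fint\psi\,\nabla\triangle^{-1}f\cdot\nabla\psi+\E\Big[(\lambda_L-\bar\lambda_L)\fint\psi^2\Big].\]
By Lemma~\ref{lem:lin} the first term is $O(\mu^2s)$. Since $\fint\psi^2\lesssim L^2\fint|\nabla\psi|^2$, the second is $O(L^{1-d/2}\mu s)$. Hence $|\tilde s^2-s^2|\lesssim\mu^2s$, and so $|\tilde s-s|\lesssim\mu^2$.

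\step2 Computation of $s$.
Let $\beta(k):=\int_B\omega_{-k}=|B|+O(|k|^2)$. For $k\ne0$ we have $\E|\hat f(k)|^2=L^{-d}\rho_L|\beta(k)|^2S_L(k)$, and
\[s^2=(1-\bar\lambda_L)^{-2}\sum_{k\ne0}|\xi\cdot\bar G_L(k)e|^2\,\E|\hat f(k)|^2.\]
The modes $|k|>1$ contribute $O(1)$, because $|f|\le1$. For $|k|\le1$ we have $|(\beta(k)-|B|)\bar G_L(k)|\lesssim1$ and $S_L\lesssim1$. By the triangle inequality in $\ell^2$, replacing $\beta$ by $|B|$ changes $s$ by $O(1)$. This proves~\eqref{eq:T2}. The bounds on $\Bb$ give $|\bar G_L(k)e|\simeq|k|^{-2}|P_ke|$. Summing over an orthonormal basis of vectors $\xi$, we deduce~(i) and~(ii).
\end{proof}

\section{Large-volume limit}

\begin{proof}[Proof of Theorem~\ref{th:3}]
We split the proof into three steps.

\step1 Convergence of $\bar G_L$.
Let $h\in C^\infty_c(\R^d;\Md)$ be supported in $B_R$, with $R\ge16$, and set $w:=\Pi h$. Let $\Pi^{(r)}$ be the projection onto the symmetrized gradients of admissible fields in $H^1_0(B_r)^d$. It depends only on $\Pc_L\cap B_{r+1}$, and $\langle h,\Pi^{(r)}h\rangle\le\langle h,\Pi h\rangle=\|w\|^2$.

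Let $n\ge1$ and $r:=4^nR\le L/10$. With probability at least $1-C/R$, the radii $R,4R,\dots,4^{n-1}R$ are all regular. For one of them, the annulus $O$ of Lemma~\ref{lem:cac} satisfies $\|w\|_O^2\le\|h\|^2/n$. The field $\tilde y$ in~\eqref{eq:cac0} then gives
\[\langle h,\Pi^{(r)}h\rangle\ge2\operatorname{Re}\langle h,\tilde y\rangle-\|\tilde y\|^2\ge\|w\|^2-C\|h\|^2/n.\]
Thus $\E\langle h,\Pi h\rangle$ is within $C(\frac1n+\frac1R)\|h\|^2$ of $\E\langle h,\Pi^{(r)}h\rangle$, which converges as $L\uparrow\infty$ by (Stab). As $n$ and $R$ can be taken arbitrarily large, $\mathcal Q(h):=\lim_L\E\langle h,\Pi h\rangle$ exists. It inherits the orthogonal symmetries of $\Pc$.

Let $\bar m_\infty$ be the symbol associated with a limit point of the bounded family $(\Bb_L)_L$. Proposition~\ref{prop:syst} shows that
\[\lim_{t\uparrow\infty}\mathcal Q\big(t^{-d/2}h(\cdot/t)\big)=\langle h,\bar m_\infty(-i\nabla)h\rangle_{\Ld^2(\R^d)}.\]
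So $\bar m_\infty$ does not depend on the limit point, and neither does the symbol $\bar G$ that it determines. In the isotropic case, $\bar G$ is $O(d)$-covariant and homogeneous, and $\bar G(k)k=0$. Hence it is a constant multiple of $P_k/|k|^2$.

\step2 Proof of~(i).
For $d=2,3$, set $k=2\pi j/L$ in~\eqref{eq:T2} and use dominated convergence, with $\sum_{j\ne0}|j|^{-4}<\infty$. For $d=4$, the modes $r\le|k|\le1$ contribute $O_r(1)$ to the sum. For the remaining modes, use (Stab) and compare the sum with $(2\pi)^{-4}\int_{1/L<|k|<r}|\xi\cdot\bar G(k)e|^2dk$, then let $r\downarrow0$. In all cases the remainder $O(\mu^2)$ is negligible. Formula~\eqref{eq:CL} follows from $\rho|B|^2=\frac{4\pi}3\lambda$ and the identity $\sum_j|P_je|^2|j|^{-4}=\frac23\sum_j|j|^{-4}$, which holds by cubic symmetry.

\step3 Proof of~(ii).
Let $\Phi_L:=L^{\frac d2-2}\phi(L\cdot)$. By~\eqref{eq:T1b}, replacing $\phi$ by $\bar\phi$ changes $\Phi_L$ by $o(1)$ in $\Ld^2(\Omega\times Q_1)$. After this replacement, any finite set of Fourier coefficients converges in law to that of $\Phi$. The modes $|j|>n$ have mean square $\lesssim\sum_{|j|>n}|j|^{-4}$, uniformly in $L$. Hence $\Phi_L\to\Phi$ in law in $\Ld^2(Q_1)^d$.

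Let $F$ be bounded and Lipschitz. By~\eqref{eq:T1a},
\[\E^\circ\big[F(L^{\frac d2-2}V)\big]=\bar\lambda_L^{-1}\,\E\int_{Q_1}\one_\Ic(Lx)F(\Phi_L(x))\,dx+o(1).\]
The functions $\one_\Ic(L\cdot)-\bar\lambda_L$ are bounded, and each of their Fourier coefficients tends to $0$ in $\Ld^2(\Omega)$ by Lemma~\ref{lem:lin}. The functions $F(\Phi_L)$ are bounded and tight in $\Ld^2(Q_1)$. So the right-hand side converges to $\E\int_{Q_1}F(\Phi)=\E[F(\Phi(0))]$.
\end{proof}

\appendix
\section{Size of clusters}\label{app}
The idea is to apply the variance inequality to a smoothed first-passage time, namely the free energy of a polymer on coarse paths.

\begin{proof}[Proof of Proposition~\ref{prop:clust}]
Extend the configuration periodically to $\R^d$. Call a site $z\in\Z^d$ \emph{open} if $B_{d+4}(z)$ contains the centers of two linked particles, and \emph{closed} otherwise. A site is open with probability $\lesssim\e_*$. Paths move between sites at $\ell^\infty$-distance $1$. A chain of linked particles is followed by a path of open sites.

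Let $H_n(y)$ be the least number of closed sites on a path in $y+[-3n,3n]^d$ from $y+[-n,n]^d$ to the boundary of the larger cube, and let $H_n:=H_n(0)$. Changing the state of $j$ sites changes $H_n(y)$ by at most $j$. Set $N:=d(d+1)+1$. In Steps~1 and~2, $n$ is large, $n\le L/10$, and
\[m:=\lfloor n^{\frac1{d+2}}\rfloor,\qquad K:=\lfloor n/(4m)\rfloor\simeq m^{d+1}.\]
We assume there that
\begin{equation}\label{eq:ind}
\Pm[H_m<\sqrt m]\le m^{-N},
\end{equation}
and we show that, with constants depending only on $d,\varpi,p$,
\begin{equation}\label{eq:ind2}
\Pm[H_n<\sqrt n]\le C_pn^{-p}\qquad\text{for all $p$.}
\end{equation}

\step1 Coarse paths.
Let $\Sigma$ be the set of self-avoiding paths of $K$ sites in $m\Z^d$ that start in $[-n-m,n+m]^d$. Then $\sharp\Sigma\le\exp(CK)$, and these paths involve $\lesssim K^d$ sites in total. For $\sigma\in\Sigma$ let
\[X_\sigma:=\sum_{y\in\sigma}\big(H_m(y)\wedge\sqrt m\big).\]
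Consider a path in the definition of $H_n$, and the sequence of blocks $y+[0,m)^d$, $y\in m\Z^d$, that it visits. Erasing loops and keeping the first $K$ blocks gives some $\sigma\in\Sigma$. For each $y\in\sigma$ the path has at least $H_m(y)$ closed sites in $y+[-3m,3m]^d$, and a site lies in at most $7^d$ such cubes. So $H_n\ge7^{-d}\min_\sigma X_\sigma$. With $\beta:=m^{-1/4}$, define
\[F:=-\frac1\beta\log\Big(\frac1{\sharp\Sigma}\sum_{\sigma\in\Sigma}\exp(-\beta X_\sigma)\Big).\]
Then $0\le F\le K\sqrt m$ and $\min_\sigma X_\sigma\ge F-CKm^{1/4}$. By~\eqref{eq:ind}, we have $F=K\sqrt m$ with probability at least $1-CK^dm^{-N}\ge\frac34$. Hence $\E F\ge\frac34K\sqrt m$.

\step2 Concentration.
Let $\nu$ be the probability measure on $\Sigma$ proportional to $\exp(-\beta X_\sigma)$. Let $A_x$ be the set of coarse paths that meet $B_{Cm}(x)$. Suppose first that $\ell^d\le m^{1/4}$. A change of the configuration in $B_\ell(x)$ affects $\lesssim\ell^d$ sites and $O(1)$ of the variables $H_m(y)$, $y\in m\Z^d$. So it changes $X_\sigma$ by at most $C\ell^d\one_{A_x}(\sigma)$. Since $\beta\ell^d\le1$,
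\[|F'-F|=\frac1\beta\Big|\log\int\exp\big(-\beta(X'_\sigma-X_\sigma)\big)\,d\nu(\sigma)\Big|\lesssim\ell^d\nu(A_x).\]
Therefore
\[\int(\partial_{\ell,x}F)^2dx\lesssim\ell^{2d}\int\nu(A_x)\,dx\lesssim\ell^{2d}Km^d.\]
If instead $\ell^d>m^{1/4}$, then $n\lesssim\ell^C$, and trivially $\int(\partial_{\ell,x}F)^2dx\lesssim n^2(n+\ell)^d\lesssim\ell^C$. Lemma~\ref{lem:mom} gives $\nm{2p}{F-\E F}^2\lesssim Km^d$. Hence
\[\Pm\big[F\le\tfrac12K\sqrt m\big]\lesssim(m^{d-1}/K)^p\lesssim m^{-2p}.\]
Outside this event, $H_n\ge\frac14 7^{-d}K\sqrt m\ge\sqrt n$. This proves~\eqref{eq:ind2}.

\step3 Conclusion.
Choose $n_0$, depending only on $d$ and $\varpi$, such that Steps~1 and~2 apply for $n\ge n_0$ and $C_{N+1}\le n_0$. For such $n$, \eqref{eq:ind2} implies~\eqref{eq:ind} at scale $n$. Next choose $\e_*$ so small that all sites in $[-3n_0,3n_0]^d$ are closed with probability at least $1-n_0^{-N}$. Then~\eqref{eq:ind} holds for all $m\le n_0$. By induction, \eqref{eq:ind2} holds for all $n_0\le n\le L/10$.

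If $H_n>0$, no chain of linked particles joins $B$ to the complement of $[-4n,4n]^d$. In that case every cluster with a center in $B$ has $\lesssim n^d$ particles. Since a cluster never has more than $CL^d$ particles, all moments are bounded uniformly in $L$.
\end{proof}

\end{document}
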